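\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,latexsym}
\title{Scaling theory of the Anderson transition\\ on diamond lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}
\newtheorem{proposi}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\MM}{{\mathbb M}}
\newcommand{\EE}{{\bf E}}
\newcommand{\Ll}{{\cal L}}
\newcommand{\Rr}{{\cal R}}
\newcommand{\Tt}{{\cal T}}
\newcommand{\Ww}{{\cal W}}
\newcommand{\Cc}{{\cal C}}
\newcommand{\Aa}{{\cal A}}
\newcommand{\Oo}{{\cal O}}
\newcommand{\g}{{\sf g}}
\newcommand{\Proof}{\noindent{\bf Proof.}\ }
\newcommand{\Endproof}{\hfill$\Box$\vspace{.2cm}}

\begin{document}
\maketitle

\begin{abstract}
Networks of quantum wires joined by Haar distributed unitary scatterers model
Anderson localization without time reversal invariance. To every conductor we
associate a probability density on the product of the hyperbolic plane and the
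sphere, in such a way that series connection becomes convolution. This gives a
quantum version of Rayleigh's monotonicity law and turns Ohm's law into an
inequality. On hierarchical diamond lattices of dimension $d\leq2$ it follows
that the network is localized at every coupling. For $d>2$ there is a
metal-insulator transition, and the conductivity vanishes continuously. If the
scale factor of the lattice is large, the critical point is unique, the
conductance there has a universal mean and variance, and the critical exponents
exist and satisfy Wegner's scaling relation.
\end{abstract}

\section{Introduction}

A {\sl conductor} with $L$ channels is a possibly random unitary matrix
$$
X\;=\;\left(\begin{array}{cc} r & t'\\ t & r'\end{array}\right)
$$
with blocks of size $L\times L$ and $t\neq0$ almost surely. The eigenvalues
$T_1,\ldots,T_L\in[0,1]$ of $t^*t$ are its transmission eigenvalues,
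$\g=\sum_iT_i$ is its Landauer conductance, and $g=g(X)=\EE\,\g$. Two
independent conductors can be combined in two ways. The parallel connection
$X\|Y$ is the blockwise direct sum. For the series connection $X\circ Y$, the
right channels of $X$ and the left channels of $Y$ are attached to a vertex
whose scattering matrix is independent and Haar distributed on U$(2L)$, and all
multiple reflections are summed coherently. If the channel numbers differ,
closed channels ($T_i=0$) are added first.

Fix a power of two $\ell\geq2$ and an integer $b\geq1$. Let $\Rr X$ consist of
$b$ parallel branches, each made of $\ell$ copies of $X$ in series, all copies
being independent. For $\gamma>0$ let $X_0$ be a non-random bond with
$\lfloor\gamma\rfloor$ open channels ($T_i=1$) and one more channel with
$T=\gamma-\lfloor\gamma\rfloor$, so that $g(X_0)=\gamma$. Then $X_n=\Rr^nX_0$ is
the quantum network on the diamond lattice \cite{BO} of length $N=\ell^n$ and
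cross section $b^n=N^{d-1}$, where
$$
d\;=\;1+\frac{\log b}{\log\ell}\;.
$$
Write $g_n(\gamma)=g(X_n)$ and define conductivity and localization length by
$$
\sigma(\gamma)\;=\;\lim_{n\to\infty}N^{2-d}\,g_n(\gamma)\;,
\qquad
\frac1{\xi(\gamma)}\;=\;\liminf_{n\to\infty}\;\frac1N\,\log\frac1{g_n(\gamma)}\;.
$$

\begin{theo}\label{theo-phases}
{\rm (i)} $g_n(\gamma)$ is non-decreasing in $\gamma$, and $N^{2-d}g_n(\gamma)$
is non-increasing in $n$. In particular, $\sigma(\gamma)$ exists.

\noindent{\rm (ii)} If $d\leq2$, then $\xi(\gamma)<\infty$ for every $\gamma$.

\noindent{\rm (iii)} If $d>2$, there are $0<\gamma_-\leq\gamma_+<\infty$ such
that $\xi(\gamma)<\infty$ exactly for $\gamma<\gamma_-$, and $\sigma(\gamma)>0$
exactly for $\gamma>\gamma_+$.

\noindent{\rm (iv)} If $d>2$, then $\sigma$ is continuous. In particular,
$\sigma(\gamma)\to0$ as $\gamma\downarrow\gamma_+$.
\end{theo}

These are predictions of the scaling theory of localization \cite{Weg,AALR}.
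Item (iv) excludes the minimum metallic conductivity proposed by Mott
\cite{Mot}. Item (ii) is delicate for $d=2$ because, without time reversal
invariance, the leading weak localization correction vanishes. For the Anderson
model on $\ZZ^d$, recent preprints prove pure point spectrum in $d=2$
\cite{OA2}, and in $d\geq3$ extended states at weak disorder \cite{OA1} and
Wigner-Dyson statistics at a coupling that decays with the volume \cite{YY}.
The first of these uses the symmetry of the scattering matrix, hence time
reversal invariance, and the other two concern the interior of the metallic
phase. Mobility edges have been studied on trees \cite{AW,AL}. For the
$H^{2|2}$ sigma model, a simplified substitute for the quantum problem, a
transition and a monotonicity property are known \cite{DSZ,Pou}.

The second result describes the critical point itself.

\begin{theo}\label{theo-critical}
Let $\delta>0$, $2+\delta\leq d\leq1/\delta$ and $\ell\geq\ell_0(\delta)$.

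\noindent{\rm (i)} There is a single critical point
$\gamma_c=\gamma_-=\gamma_+$.

\noindent{\rm (ii)} At $\gamma_c$, mean and variance of the conductance of $X_n$
converge to finite positive limits.

\noindent{\rm (iii)} The same limits are obtained from every non-random bond,
whatever its transmission eigenvalues, for which $\xi=\infty$ and $\sigma=0$.

\noindent{\rm (iv)} There is $\nu\in(0,\infty)$ such that, as
$\gamma\uparrow\gamma_c$ and $\gamma\downarrow\gamma_c$ respectively,
$$
\xi(\gamma)\;=\;(\gamma_c-\gamma)^{-\nu+o(1)}\;,
\qquad
\sigma(\gamma)\;=\;(\gamma-\gamma_c)^{(d-2)\nu+o(1)}\;.
$$
\end{theo}

The relation between the two exponents is Wegner's scaling law \cite{Weg}. The
case $d=3$ corresponds to $b=\ell^2$. Migdal-Kadanoff recursions for the
Anderson transition go back to Shapiro \cite{Sha}. Here the number of channels
grows with the scale and no approximation is made: $X_n$ is a product of random
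transfer matrices in the Lorentz group U$(L,L)$ with $L$ proportional to
$N^{d-1}$. This is the regime of a $d$-dimensional cube for which
Schulz-Baldes \cite{SB} proposed to analyze the transfer matrix dynamics.

The limits of the results should be stated as well. Nothing is proved about
$\ZZ^d$, since the method needs the series-parallel structure. Only the unitary
symmetry class is treated. Whether $\gamma_-=\gamma_+$ for small $\ell$ is left
open. Finally, $\nu$ depends on $\ell$ as well as on $d$.

\vspace{.2cm}

The proofs use the generating function $Z$ in \eqref{eq-Z}, which is familiar
from the comparison of the DMPK equation with Efetov's sigma model
\cite{Rej,BF,Bee}. Its expansion in products of Legendre functions is the
Fourier analysis of Zirnbauer \cite{Zir}, used in \cite{MMZ} to solve the
diffusive wire. The new observation is that $\log Z$ is subharmonic for
{\sl every} conductor. As a consequence, quantum series connection is an
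ordinary random walk with positive transition probabilities
(Theorem~\ref{theo-series}). No supersymmetry is needed.

\vspace{.2cm}

Section~\ref{sec-tools} lists the facts from harmonic analysis that are used.
Section~\ref{sec-steps} constructs the random walk and derives the inequalities
of Rayleigh and Ohm. Section~\ref{sec-diamond} proves
Theorems~\ref{theo-phases} and \ref{theo-critical}.

\section{Harmonic equipment}\label{sec-tools}

Everything in this section is classical.

\subsection{The product of the hyperbolic plane and the sphere}

Let $\MM$ be the product of the hyperbolic plane and the unit sphere, with base
point $o$. A function on $\MM$ is radial if it depends only on the distances
$r$ and $\theta$ from $o$ in the two factors. We use the coordinates
$$
x=\sinh^2\tfrac r2\;,\quad y=\sin^2\tfrac\theta2\;,\quad s=x+y\;,\quad
u=1+2x\;,\quad v=1-2y\;.
$$
Integrals and convolutions refer to the volume divided by $8\pi^2$. For radial
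functions this measure is $2\,dx\,dy$, so the variable $s\in[0,1]$ has the
distribution $2s\,ds$. Laplacian and gradient are
$$
\Delta=\partial_x\,x(1+x)\,\partial_x+\partial_y\,y(1-y)\,\partial_y\;,\qquad
\nabla f\cdot\nabla h=x(1+x)f_xh_x+y(1-y)f_yh_y\;.
$$
The function $G=1/(2s)$ is harmonic away from $o$. Hence
$\Ll f=G^{-1}\Delta(Gf)$ has no constant term, and
$\Ll(fh)=f\Ll h+h\Ll f+2\nabla f\cdot\nabla h$.

For $k\geq0$ and integers $m\geq0$ set
$$
\chi_{k,m}\;=\;P_{-\frac12+\imath k}(u)\,P_m(v)\;,\qquad
\Omega\;=\;k^2+(m+\tfrac12)^2\;\geq\;\tfrac14\;,
$$
where $P_\alpha$ is the Legendre function. Then $-\Delta\chi=\Omega\chi$ and
$|\chi|\leq\chi_{0,0}\leq1$. The transform $\hat f(k,m)=\int f\chi_{k,m}$ of
radial functions turns convolutions into products and is injective on
$L^1+L^2$. Inversion and Plancherel formula hold with the measure
$d\omega=\sum_m(2m+1)\,k\tanh(\pi k)\,dk$. We also need Mehler's formula and the
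transform of $G$,
\begin{equation}\label{eq-mehler}
\int_1^\infty\frac{P_{-\frac12+\imath k}(u)}{w+u}\,du
\;=\;\frac{\pi\,P_{-\frac12+\imath k}(w)}{\cosh(\pi k)}\;,\qquad
\hat G\;=\;\frac1\Omega\;,
\end{equation}
see \cite{Leb}. Note that $G\chi_{0,0}$ is integrable. Finally, for
$s\leq\frac12$,
\begin{equation}\label{eq-chi}
1-\chi\;\leq\;C\,\Omega s\;,\qquad
1-|\chi|\;\geq\;c\,\min\{1,\Omega x,\Omega y\}\;.
\end{equation}
The first bound follows by integrating the Legendre equations. The second
follows from $|P_m(v)|\leq(1+m(m+1)(1-v^2))^{-1/4}$ \cite{Mar} and from
$P_{-1/2+\imath k}(\cosh r)=\frac{\sqrt2}\pi\int_0^r\cos(kt)(\cosh r-\cosh
t)^{-1/2}dt$, in which the weight is at least $c/r$ and has total mass at most
$1-cr^2$.

\subsection{Spherical functions of the Lorentz group}

A conductor with invertible $t$ has a transfer matrix $\Tt\in\,$U$(L,L)$.
Transfer matrices multiply when conductors are joined, and the double coset of
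$\Tt$ under $K=\,$U$(L)\times\,$U$(L)$ is labelled by the numbers
$w_i=2/T_i-1\geq1$ \cite{Bee}. The theorem of Berezin and Karpelevich
\cite{BK,Hoo} states the following. If the complex numbers
$\alpha_j(\alpha_j+1)$, $j=1,\ldots,L$, are distinct, then
\begin{equation}\label{eq-BK}
\det\bigl(P_{\alpha_j}(w_i)\bigr)_{i,j}\Big/\prod_{i<j}(w_i-w_j)
\end{equation}
is a non-zero multiple of a spherical function $\psi$, that is,
$\psi({\bf1})=1$ and $\int_K\psi(\Tt\kappa\Tt')\,d\kappa=\psi(\Tt)\psi(\Tt')$.

\section{Conductors as random steps}\label{sec-steps}

\subsection{The step distribution}

For a conductor $X$ define radial functions on $\MM$ by
\begin{equation}\label{eq-Z}
z=\prod_iz_i\;,\quad z_i=\frac{1-yT_i}{1+xT_i}\;,\qquad
Z=\EE\,z\;,\qquad\Phi=G\,(1-Z)\;,\qquad\phi=-\Delta\Phi=G\,\Ll Z\;.
\end{equation}
With $a_i=T_i/(1+xT_i)$ one has $z_i=1-sa_i$. Thus
$\Phi=\frac12\,\EE\sum_ia_i\prod_{j<i}z_j$ is smooth and
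$0\leq\Phi\leq\min\{G,g/2\}$. The function $z$ decreases in $x$ and in $y$.
Moreover, for two samples with conductances $\g,\g'$ and for $s<1$,
\begin{equation}\label{eq-zbounds}
(1-s)^{\g}\;\leq\;z\;\leq\;e^{-\g s/(1+s)}\;,\qquad
\nabla\log z\cdot\nabla\log z'\;\geq\;\g\,\g'\,s(1-s)\;.
\end{equation}
The last bound holds because $-\partial_x\log z\geq\g/(1+x)$ and
$-\partial_y\log z\geq\g$.

\begin{proposi}\label{prop-step}
{\rm (i)} $D=Z\Ll Z-|\nabla Z|^2$ is non-negative.

\noindent{\rm (ii)} $\phi$ is a bounded probability density on $\MM$, with
$\hat\phi=\Omega\,\hat\Phi$ and $\Phi=G*\phi$.

\noindent{\rm (iii)} $\EE\,\g=2\,\Phi(o)$, $\;\EE\,\g^2=2\,\phi(o)$ and
$\int\phi\,\log(1+x)=\int GZ$.

\noindent{\rm (iv)} $\|\phi\|_2\leq(g+C)/\sqrt8$ with an absolute constant $C$.
\end{proposi}

\Proof Differentiation gives the identity on which everything rests:
\begin{equation}\label{eq-key}
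\Ll\log z_i\;=\;\frac{T_i^2\,(1-T_i)\,s^2}{(1+xT_i)^2\,(1-yT_i)^2}\;\geq\;0\;.
\end{equation}
As $\Ll z=z\,\Ll\log z+z\,|\nabla\log z|^2$, one has
\begin{equation}\label{eq-D}
D\;=\;Z\;\EE\bigl(z\,\Ll\log z\bigr)\;+\;
\Bigl(\EE\,z\;\;\EE\bigl(z\,|\nabla\log z|^2\bigr)
-\bigl|\EE(z\,\nabla\log z)\bigr|^2\Bigr)\;,
\end{equation}
and both terms are non-negative. This proves (i) and $\phi\geq0$.

By linearity and Minkowski's inequality, the remaining claims need only be shown
for non-random $X$. Then $\Phi$ is rational and $\Phi=1/(2x)+\Oo(x^{-2})$.
Green's formula with the functions $1$, $\chi_{k,m}$ and $\log(1+x)$, the last
of which has Laplacian $1$, gives $\int\phi=1$, $\hat\phi=\Omega\hat\Phi$ and the
last identity in (iii). By \eqref{eq-mehler}, $\Phi=G*\phi$. The product rule
gives
$$
\phi\;=\;\sum_i\frac{a_i^2\,(1+2x-xT_i)}{2\,(1+xT_i)}\prod_{h\neq i}z_h
\;+\;\sum_{i\neq j}a_ia_j\,\frac{x(1+x)z_iz_j+y(1-y)}{2s}\prod_{h\neq i,j}z_h\;.
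$$
Hence $\phi(o)=\g^2/2$, while $\Phi(o)=\g/2$ is clear. With
$a=\sum_ia_i\in[\g/(1+s),\g]$ it also follows that
$\phi\leq\frac12(1+2s)\,a^2e^{-sa+2\min\{s,1\}}$. For $s\geq1$ this is at most
$C$. Therefore $\phi$ is bounded and
$$
\int\phi^2\;\leq\;C+\frac{\g^4}4\int_0^1(1+Cs)\,e^{-2\g s/(1+s)}\,2s\,ds
\;\leq\;\frac{\g^2}8+C\g+C\;,
$$
which gives (iv). \Endproof

\subsection{Series connection and Rayleigh's law}

\begin{theo}\label{theo-series}
For independent conductors,
$$
Z_{X\|Y}\;=\;Z_X\,Z_Y\;,\qquad
\phi_{X\circ Y}\;=\;\phi_X*\phi_Y\;,\qquad
\Phi_{X\circ Y}\;=\;\phi_X*\Phi_Y\;=\;\Phi_X*\phi_Y\;.
$$
Consequently, the mean conductance of a series-parallel network does not
decrease if a transmission eigenvalue of a bond is raised or a parallel branch
is added.
\end{theo}

\Proof The first identity is obvious. For the others we may take $X,Y$
non-random. Suppose first that all $T_i>0$. In the variables $u,v,w_i$,
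$$
\Phi\;=\;\frac1{u-v}\Bigl(1-\prod_i\frac{w_i+v}{w_i+u}\Bigr)\;.
$$
This is the value at $w=-v$ of the polynomial of degree less than $L$ that
interpolates $w\mapsto1/(w+u)$ at $w_1,\ldots,w_L$. Let
$\sum_{m<L}c_mP_m$ be the polynomial interpolating $P_{-1/2+\imath k}$ at the
same points. By \eqref{eq-mehler}, $\hat\Phi(k,m)$ vanishes for $m\geq L$, and
for $m<L$ it is $c_m$ times a non-zero constant. By Cramer's rule, $c_m$ is a
non-zero multiple of \eqref{eq-BK} with the indices $0,\ldots,L-1$, except that
$m$ is replaced by $-\frac12+\imath k$. Thus $\hat\Phi(k,m)$ is a multiple of a
spherical function of the transfer matrix, and it is bounded because
$\Phi\leq G$.

The law of the transfer matrix of the vertex is invariant under $K$ from both
sides. Applying the product formula twice gives
\begin{equation}\label{eq-mult}
\hat\Phi_{X\circ Y}(k,m)\;=\;\beta_L(k,m)\;\hat\Phi_X(k,m)\,\hat\Phi_Y(k,m)\;,
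\qquad m<L\;,
\end{equation}
with $\beta_L$ independent of $X$ and $Y$. By dominated convergence this extends
to conductors with closed channels.

Closing some channels of a Haar unitary leaves a Haar unitary on the others, by
invariance. So adding closed channels to $X$ and $Y$ changes none of the three
transforms in \eqref{eq-mult}. As $\hat\Phi(k,m)\neq0$ for $m+1$ open channels,
$\beta_L(k,m)$ is independent of $L>m$. Now let $X$ and $Y$ consist of $L$ open
channels and let $L\to\infty$. The conductance of $X\circ Y$ is that of the
vertex, which has mean $L/2$ and bounded variance \cite{Bee}. All three
functions $Z$ thus tend to $0$ away from $o$, and \eqref{eq-mult} becomes
$\hat G=\beta\,\hat G^2$. Hence $\beta=\Omega$, which proves the convolution
formulas.

Since $Z\geq0$ and $\phi\geq0$, both connections preserve the pointwise order of
the functions $\Phi$. Raising a $T_i$ or adding a branch increases $\Phi$, and
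$g=2\Phi(o)$. \Endproof

For example, one open channel has $\Phi=1/(1+u)$ and $\phi=2/(1+u)^2$. Two of
them in series give $\EE\,\g=2\int\phi\Phi=\frac12$ and
$\EE\,\g^2=2\int\phi^2=\frac13$, the moments of the uniform law, as they must.

\subsection{Ohm's law as an inequality}

Let $\rho=\EE\,\g^2/g^2-1$ denote the relative variance of the conductance.

\begin{proposi}\label{prop-ohm}
Let $g',\rho'$ belong to the series connection of two independent copies of $X$.
Then
\begin{equation}\label{eq-ohm}
g'\;=\;\frac g2-\int G^2D\;\leq\;\frac g2\;,
\end{equation}
\begin{equation}\label{eq-moments}
g'\;\geq\;\frac g{2\,(1+\rho+1/g)}\;,\qquad
(1+\rho')\,g'^2\;\leq\;\frac{(g+C)^2}4\;.
\end{equation}
\end{proposi}

\Proof One has $g=2\int G\phi$ and $g'=2\int\Phi\phi$, so that
$g-g'=2\int G^2Z\Ll Z$. The parallel connection of two copies has mean $2g$,
which gives $g=\int G^2\Ll(Z^2)=2\int G^2(Z\Ll Z+|\nabla Z|^2)$. These two
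identities imply \eqref{eq-ohm} and $g'=2\int G^2|\nabla Z|^2$. Insert
\eqref{eq-zbounds} into the latter. For independent samples $\g_1,\g_2$,
$$
g'\;\geq\;\EE\int_0^1\g_1\g_2\,(1-s)^{\g_1+\g_2+1}ds
\;=\;\EE\,\frac{\g_1\g_2}{\g_1+\g_2+2}
\;\geq\;\frac{g^4}{\EE\,\g_1\g_2(\g_1+\g_2+2)}\;,
$$
by the Cauchy-Schwarz inequality. This is the first bound in
\eqref{eq-moments}. The second follows from
$(1+\rho')g'^2=2\,\phi*\phi(o)=2\|\phi\|_2^2$. \Endproof

\section{Diamond lattices}\label{sec-diamond}

Theorem~\ref{theo-phases}(i) follows from Theorem~\ref{theo-series} and
\eqref{eq-ohm}, because a branch is obtained by $\log_2\ell$ doublings. For
fixed $n$, all averages below are continuous in $\gamma$. We write
$\lambda=\log\ell$.

\subsection{The insulating phase}

Set $f(X)=\hat\phi(0,0)=\frac14\int\Phi\,\chi_{0,0}$.

\begin{lemma}\label{lem-ins}
If $b\,f(X_n)^{\ell-1}\leq q<1$, then
$1/\xi\geq\ell^{-n}\log(1/q)/(\ell-1)$. Such an $n$ exists whenever
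$\Phi_{X_n}\to0$ almost everywhere along a subsequence, in particular if
$g_n\to0$.
\end{lemma}

\Proof The quantity $f$ is multiplicative in series, and subadditive in parallel
because $1-ZZ'\leq(1-Z)+(1-Z')$. So $h_n=b^{1/(\ell-1)}f(X_n)$ satisfies
$h_{n+1}\leq h_n^\ell$. By \eqref{eq-zbounds}, $f\geq c\,\EE\min\{\g,1\}\geq
c\,g/L$, and $X_n$ has only $\Oo(b^n)$ channels. This gives the first claim. The
second follows from $\Phi\leq\min\{G,g/2\}$ by dominated convergence. \Endproof

Hence the set $\{\xi<\infty\}$ is open. It contains all small $\gamma$, and by
monotonicity it is an interval $(0,\gamma_-)$.

\subsection{Localization up to dimension two}

\noindent{\bf Proof} of Theorem~\ref{theo-phases}(ii). If $b<\ell$, then
$g_n\to0$ and Lemma~\ref{lem-ins} applies. Let $b=\ell$. Then $g_n$ decreases,
so the defect $\int G^2D$ of every doubling in the step from $X_n$ to $X_{n+1}$
tends to zero.

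Encode a sample by the measure $\pi=\sum_iT_i\delta_{T_i}$ on $[0,1]$, so that
$$
\log z\;=\;\int\frac1T\,\log\frac{1-yT}{1+xT}\;\pi(dT)\;,
$$
where the integrand equals $-s$ at $T=0$. The mean mass of $\pi$ is at most
$\gamma$. Along a subsequence, the measures of $X_n$ and of $X_n\circ X_n$
therefore converge in law. For $x>0$ and $0<y<1$, all expressions averaged in
\eqref{eq-D} are bounded continuous functions of $\pi$. By Fatou's lemma, both
terms in \eqref{eq-D} vanish for the limit of $X_n$. By \eqref{eq-key}, the
first term forces $\pi$ to be supported by $\{0,1\}$. The second forces it to be
non-random. The limit of $Z_{X_n}$ is thus
\begin{equation}\label{eq-special}
Z\;=\;e^{-Ws}\,\Bigl(\frac{1-y}{1+x}\Bigr)^J\;,\qquad W\geq0\;,\quad
J\in\{0,1,2,\ldots\}\;.
\end{equation}
The limit of $X_n\circ X_n$ has the same form, with parameters $W',J'$. For
$\ell>2$ this follows in the same way. For $\ell=2$ one applies the argument to
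$X_{n+1}$, whose measure is the sum of two independent copies of that of
$X_n\circ X_n$.

If $W=J=0$, Lemma~\ref{lem-ins} concludes the proof. Suppose not.
Proposition~\ref{prop-step}(ii) holds for \eqref{eq-special} with the same
proof, and \eqref{eq-mult} passes to the limit. So the limits have probability
densities satisfying $\phi'=\phi*\phi$. Here $\phi=GZ|\nabla\log Z|^2$. For
large $u$, its marginal density in $u$ is comparable to $u^{-J-1}$ if $W=0$, and
lies between $e^{-Cu}$ and $e^{-cu}$ if $W>0$. The same holds for $\phi'$. On the
other hand, the coordinate $u$ after two independent steps is
$$
U\;=\;u_1u_2+\sqrt{(u_1^2-1)(u_2^2-1)}\,\cos\vartheta
$$
with uniform $\vartheta$. Hence $u_1/(2u_2)\leq U\leq2u_1u_2$, and
$U\geq u_1u_2$ for half of the angles. If $W>0$, then $U$ has all moments but no
exponential moment, which fits neither form. If $W=0$, then $\EE\,U^p<\infty$
exactly for $p<J$, so $W'=0$ and $J'=J$. But then two conductors with $J$ open
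channels would have mean conductance $J$ in series, contradicting
\eqref{eq-ohm}. \Endproof

\subsection{The metallic phase}

\begin{lemma}\label{lem-metal}
Let $b>\ell$. There are $A,\epsilon_0,C'>0$, depending only on a positive lower
bound for $b/\ell-1$, such that
$\epsilon(X)=\ell\,(\rho+A\lambda/g)\leq\epsilon_0$ implies
$$
\lim_{n\to\infty}(\ell/b)^n\,g(\Rr^nX)\;\geq\;g\,e^{-C'\epsilon(X)}\;.
$$
\end{lemma}

\Proof Let $g^{(j)}$ be the mean and $\varrho_j$ the value of $\log(1+\rho)$
after $j$ doublings. By \eqref{eq-moments},
$$
g^{(j+1)}\;\geq\;\tfrac12\,g^{(j)}\,e^{-\varrho_j-1/g^{(j)}}\;,\qquad
\varrho_{j+1}\;\leq\;2\varrho_j+C/g^{(j)}\;.
$$
For $A$ large and $\epsilon=\epsilon(X)$ small, induction over $j\leq\log_2\ell$
gives $g^{(j)}\geq2^{-j}g\,e^{-2\epsilon}$ and
$\varrho_j\leq2^j(\rho+Cj/g)\leq2^j\epsilon/\ell$. The parallel connection
multiplies the mean by $b$ and divides $\rho$ by $b$. Thus
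$$
g(\Rr X)\;\geq\;\frac b\ell\,g\,e^{-2\epsilon}\;,\qquad
\epsilon(\Rr X)\;\leq\;\frac\ell b\,e^{2\epsilon}\Bigl(1+\frac{2C}A\Bigr)\epsilon
\;\leq\;\Bigl(\frac\ell b\Bigr)^{\frac12}\epsilon
$$
for suitable $A$ and $\epsilon_0$. Iteration proves the claim. \Endproof

\noindent{\bf Proof} of Theorem~\ref{theo-phases}(iii) and (iv). As a decreasing
limit of continuous functions, $\sigma$ is upper semicontinuous, hence continuous
where it vanishes. Suppose $\sigma(\gamma)>0$. Then $g_n\to\infty$, and the ratio
$g'/g\leq\frac12$ of every doubling tends to $\frac12$. The second bound in
\eqref{eq-moments} gives $\rho(X_n)\to0$, so $\epsilon(X_n)\to0$. By
Lemma~\ref{lem-metal} and continuity at fixed large $n$,
$$
\liminf_{\gamma'\to\gamma}\sigma(\gamma')\;\geq\;
(\ell/b)^ng_n(\gamma)\,e^{-C'\epsilon(X_n)}\;,
$$
and the right side tends to $\sigma(\gamma)$. So $\sigma$ is continuous. It is
also non-decreasing, and positive for large $\gamma$ by Lemma~\ref{lem-metal}
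applied to $X_0$. Hence $\{\sigma>0\}=(\gamma_+,\infty)$, and clearly
$\gamma_-\leq\gamma_+$. \Endproof

\subsection{Long branches}

From now on the hypotheses of Theorem~\ref{theo-critical} hold. Until
Section~\ref{sec-exponents}, constants depend only on $\delta$. Set
$\eta=\ell^{-1/3}$, $B=\{s\leq\ell^{-1/2}\}$ and $t(X)=\ell/g(X)$. Call $X$
{\sl regular} if $\rho\leq1$ and $\log Z\leq-gs+\lambda^3gs^2$ for $s\leq1$.
Non-random conductors are regular by \eqref{eq-zbounds}. Let
$$
p(t)\;=\;\int e^{-t\Omega}\,d\omega\;,\qquad
Q(t)\;=\;\int e^{-t\Omega}\,\frac{d\omega}\Omega\;.
$$
Here $p$ is the heat kernel of $\MM$ at $o$, and $2Q$ is the mean conductance of
a diffusive wire found in \cite{Zir,MMZ}. One has $p\asymp t^{-2}$ and
$Q\asymp t^{-1}$ for $t\leq1$, and $p\asymp Q\asymp t^{-3/2}e^{-t/4}$ for
$t\geq1$.

\begin{lemma}\label{lem-clt}
Let $Y$ be a series of $\ell-1$ or $\ell$ independent regular conductors $Y_i$
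with $\lambda^{-2}\leq t(Y_i)\leq\lambda^2$, and let $\tau=\sum_i1/g(Y_i)$. Then
$\Phi_Y(o)=Q(\tau)(1+\Oo(\eta))$ and $\phi_Y\leq p(\tau)(1+\Oo(\eta))$. For
$s\leq5\ell^{-1/2}$, moreover, $\phi_Y=p(\tau)(1+\Oo(\eta))$.
\end{lemma}

\Proof Consider one factor. Regularity, \eqref{eq-zbounds} with Jensen's
inequality, and the monotonicity of $Z$ in $x$ and $y$ give
\begin{equation}\label{eq-gauss}
\log Z=-gs\,\bigl(1+\Oo(\lambda^3\ell^{-1/2})\bigr)\;\mbox{ on }B\;,\qquad
Z\leq e^{-\ell^{1/3}}\;\mbox{ off }B\;.
\end{equation}
As $1-\hat\phi=\Omega\int GZ\chi$, the first bound in \eqref{eq-chi} yields
$1-\hat\phi=\frac\Omega g(1+\Oo(\lambda^3\ell^{-1/2}))$ for
$\Omega\leq\lambda^5$. In this range, therefore,
$\hat\phi_Y=e^{-\tau\Omega}(1+\Oo(\eta))$.

Since $\rho\leq1$, the inequalities of Paley-Zygmund and Markov show that
$g/2\leq\g\leq16g$ with probability at least $\frac1{16}$. By \eqref{eq-key} and
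\eqref{eq-zbounds}, $\phi\geq\frac12\,\EE\,\g^2(1-s)^{\g+1}\geq cg^2$ for
$s\leq1/g$. The second bound in \eqref{eq-chi} now gives
$1-|\hat\phi|\geq\int\phi\,(1-|\chi|)\geq c\min\{1,\Omega/g\}$. Use this for all
factors but two, and Plancherel's formula with Proposition~\ref{prop-step}(iv)
for those two:
$$
\int_{\Omega>\lambda^5}|\hat\phi_Y|\,d\omega\;\leq\;C\ell^3e^{-c\lambda^3}\;.
$$
This is negligible compared with $\eta\,p(\tau)$ and $\eta\,Q(\tau)$, and so is
the same integral of $e^{-\tau\Omega}$. The inversion formula and
\eqref{eq-chi} conclude the proof. \Endproof

Let $t_*\asymp\lambda$ be the largest solution of $2b\,t_*Q(t_*)=\ell$, and let
$\Ww$ be the set of regular conductors with $|t(X)-t_*|\leq1$.

\begin{lemma}\label{lem-window}
Let $X_0$ be any non-random conductor. Either $X_n\in\Ww$ and
$|t(X_n)-t_*|\leq\frac12$ for all $n$, or else there is a first $n_0$ with
$X_{n_0}\notin\Ww$. In the second case $b\,f(X_n)^{\ell-1}\leq\frac12$ or
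$\epsilon(X_n)\leq\epsilon_0$ for some $n\in[n_0,n_0+2]$.
\end{lemma}

\Proof Let $X$ be regular with $t=t(X)\in[\lambda^{-2},\lambda^2]$, and mark the
quantities of $\Rr X$ by a plus sign. By Lemma~\ref{lem-clt}, the first two
moments of the conductance of a branch are $2Q(t)$ and $2p(t)$, up to factors
$1+\Oo(\eta)$. Hence
\begin{equation}\label{eq-map}
t^+\;=\;t_*\,\frac{Q(t_*)}{Q(t)}\,\bigl(1+\Oo(\eta)\bigr)\;,\qquad
\ell\rho^+\;\leq\;C\Bigl(1+\frac1t\Bigr)t^+\;.
\end{equation}
Expanding the upper bound in \eqref{eq-zbounds} to second order for one branch
gives $\log Z^+\leq-g^+s+C\lambda^2g^+s^2$. So $\Rr X$ is regular if
$t^+\leq\lambda^2$.

As $\Omega\geq\frac14$, one has $Q(t+h)\leq e^{-h/4}Q(t)$ for $h\geq0$. Thus
$t\geq t_*+\frac12$ implies $t^+\geq1.1\,t_*$, and $t\geq1.1\,t_*$ implies
$t^+>\lambda^2$. Likewise $t\leq t_*-\frac12$ implies $t^+\leq0.9\,t_*$, and
$t\leq0.9\,t_*$ implies $t^+<\lambda^{-2}$. It remains to examine the first
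iterate with $t\notin[\lambda^{-2},\lambda^2]$.

If it has $t>\lambda^2$, we use $1-f=\frac14\int GZ\chi_{0,0}\geq c/(1+g)$,
which holds for every conductor since $Z\geq(1-s)^g$. This gives
$bf^{\ell-1}\leq be^{-c\lambda^2}\leq\frac12$.

If it has $t<\lambda^{-2}$, then $\epsilon\leq\ell\rho+A/\lambda$. Here
$\rho=0$ for $X_0$. For a later iterate, \eqref{eq-map} bounds $\ell\rho$ by
$C\lambda^{-2}$ if the predecessor has $t\geq1$, and by $C\ell/b$ if it has
$t\leq1$. \Endproof

By Lemmas~\ref{lem-ins} and \ref{lem-metal}, an orbit with $\xi=\infty$ and
$\sigma=0$ thus stays in $\Ww$ forever. Such orbits are called critical. All
$\gamma\in[\gamma_-,\gamma_+]$ give critical orbits.

\subsection{The critical point}

For two conductors let $\Psi=\Phi_{X'}-\Phi_X$ and
$\Psi^+=\Phi_{\Rr X'}-\Phi_{\Rr X}$. Let $S,S'$ be the functions $Z$ of the two
branches. Theorem~\ref{theo-series} gives the exact identity
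\begin{equation}\label{eq-diff}
\Psi^+=\Aa\Psi=M\,(\kappa*\Psi)\;,\qquad
M=\sum_{i=0}^{b-1}S^iS'^{\,b-1-i}\;,\qquad
\kappa=\sum_{j=0}^{\ell-1}\phi^{*j}*\phi'^{\,*(\ell-1-j)}\;.
\end{equation}
It also gives $GZ_{X\circ Y}=GZ_X+\phi_X*(GZ_Y)$. So $\int GZ$ is additive in
series and is finite for all iterates of non-random bonds. All the differences
$\Psi$ below are therefore in $L^1$. Put
$$
I(\Psi)\;=\;\int_B\Psi\;,\qquad
e(\Psi)\;=\;\eta\int_B|\Psi|+\int_{B^c}|\Psi|\;,
$$
and define the cones $\Cc=\{I\geq\ell^{1/8}e\}$ and $\Cc'=\{I\geq\ell^{1/4}e\}$.

\begin{lemma}\label{lem-cone}
Let $X,X',\Rr X,\Rr X'\in\Ww$, and let $\Psi\in L^1$ be real and radial. If
$\Psi\in\Cc$, then $\Aa\Psi\in\Cc'$ and $I(\Aa\Psi)\asymp\lambda\,I(\Psi)$. If
$\pm\Psi\notin\Cc$, then $e(\Aa\Psi)\leq\frac12\,e(\Psi)$.
\end{lemma}

\Proof By Lemma~\ref{lem-clt}, $\kappa\leq2\kappa(o)$ and
$\kappa(o)\asymp\ell\,p(t_*)\asymp\ell^2/(b\,t_*)$. The relative position of two
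points of $B$ has $s\leq5\ell^{-1/2}$. The same lemma therefore shows that
$\kappa*\Psi=\kappa(o)\bigl(I+\Oo(e)\bigr)$ on $B$, where $I=I(\Psi)$ and
$e=e(\Psi)$.

Next apply \eqref{eq-gauss} to $S^b$ and $S'^{\,b}$. This gives
$\int_BM\asymp b\,t_*^2/\ell^2$, and $M\leq b\,e^{-\ell^{1/3}/2}$ off $B$. Hence
$\Lambda=\kappa(o)\int_BM\asymp\lambda$. Using
$\|\kappa*\Psi\|_1\leq\ell e/\eta$ off $B$, we obtain
$$
I(\Aa\Psi)\;=\;\Lambda\,\bigl(I+\Oo(e)\bigr)\;,\qquad
e(\Aa\Psi)\;\leq\;\ell^{-1/4}\bigl(|I|+e\bigr)\;.
$$
Both claims follow. \Endproof

Since $|I(\Psi)|\leq\int_BG\leq1$ for every difference $\Psi$, a non-zero
difference of two critical orbits never lies in $\pm\Cc$. It therefore decays
geometrically in $L^1$. Applied to the orbits $(X_n)$ and $(X_{n+1})$, this
shows that $GZ_{X_n}$ has a limit $GZ_*$ in $L^1$. The limit is the same for all
critical orbits.

\begin{lemma}\label{lem-cont}
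Consider any sequence in $\Ww$ with $GZ\to GZ_*$ in $L^1$. Then $\phi$ converges
in $L^1$ and $S$ converges uniformly, with limits independent of the sequence.
\end{lemma}

\Proof The functions $Z$ are holomorphic and bounded by $1$ on the set where
$\Re e\,x>0$ and $|1-y|<1$. By Vitali's theorem, $\phi$ converges almost
everywhere. By Proposition~\ref{prop-step}(iii) and (iv), the densities $\phi$
are tight and bounded in $L^2$. So they converge in $L^1$.

Consequently $\phi^{*(\ell-1)}*\Phi$ converges uniformly, and $S$ converges
locally uniformly. It remains to see that $S$ is uniformly small for large $u$.
In the variables $(u,v)$, comparing the factors $z_i$ gives
$S(2u+1,v)\leq S(u,0)$. Monotonicity gives
$\frac12S(u,0)\log u\leq\int GS=\ell\int GZ$, which is bounded. \Endproof

\noindent{\bf Proof} of Theorem~\ref{theo-critical}(i) to (iii). For the bonds
of the introduction, with $T=\gamma-\lfloor\gamma\rfloor$,
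$$
\partial_\gamma\Phi\;=\;\frac1{2\,(1+xT)^2}\,
\Bigl(\frac{1-y}{1+x}\Bigr)^{\lfloor\gamma\rfloor}\;.
$$
For $\gamma\asymp\ell/\lambda$ this positive function has integral of order
$\gamma^{-2}$ over $B$, and at most $Ce^{-\ell^{1/3}}$ off $B$. The difference of
two bonds in $\Ww$ with $\gamma<\gamma'$ thus satisfies
\begin{equation}\label{eq-start}
\Psi\in\Cc'\;,\qquad I(\Psi)\;\asymp\;\gamma^{-2}(\gamma'-\gamma)\;.
\end{equation}
So they cannot both be critical, which proves (i).

Along a critical orbit, the first two moments of the conductance of a branch are
$2\,\phi^{*(\ell-1)}*\Phi(o)$ and $2\,\phi^{*\ell}(o)$. They converge by
Lemma~\ref{lem-cont}, because $\Phi$ and $\phi*\phi$ are uniformly bounded, and
the limits depend only on $Z_*$. Both are of order $Q(t_*)$, which is small, so
the limiting variance is positive. Multiplication by $b$ gives (ii) and (iii).
\Endproof

\subsection{The critical exponents}\label{sec-exponents}

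\noindent{\bf Proof} of Theorem~\ref{theo-critical}(iv). Constants may now depend
on $\ell$ and $b$. By Lemma~\ref{lem-cont}, the operator $\Aa$ in \eqref{eq-diff}
converges in the operator norm on radial $L^1$ to a limit $\Aa_*$ when $GZ_X$
and $GZ_{X'}$ tend to $GZ_*$. Let $\Lambda_*$ be its spectral radius. By
Lemma~\ref{lem-cone}, $\Lambda_*>1$. We shall see that
$$
\nu\;=\;\frac{\log\ell}{\log\Lambda_*}\;.
$$

First let $\Pi$ be any product of operators covered by Lemma~\ref{lem-cone}.
Then
\begin{equation}\label{eq-norm}
\|\Pi\Psi\|_1\;\geq\;c\,\|\Pi\|\,\|\Psi\|_1\;,\qquad\Psi\in\Cc'\;.
\end{equation}
Indeed, $I$ is comparable to the norm on $\Cc$. If
$\|\Psi'\|_1\leq c\|\Psi\|_1$, then $\Psi\pm\Psi'$ and their images lie in
$\Cc$. Hence
$\|\Pi(\Psi+\Psi')\|_1\leq C\,I(\Pi(\Psi+\Psi'))\leq2C\,I(\Pi\Psi)$, and
\eqref{eq-norm} follows.

Now take $\gamma\neq\gamma_c$ close to $\gamma_c$, and let $n_0$ be the exit time
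of its orbit from $\Ww$. Let $\Psi_n$ be the difference to the critical orbit,
with the sign that makes it non-negative. By \eqref{eq-start} and
Lemma~\ref{lem-cone}, $\|\Psi_0\|_1\asymp|\gamma-\gamma_c|$, and for $n<n_0$ the
$\Psi_n$ lie in $\Cc'$, grow geometrically and remain bounded. At time $n_0$ the
values of $t$ on the two orbits differ by at least $\frac12$, so that
$\Psi_{n_0}(o)\geq c$. By \eqref{eq-diff} this implies
$\|\Psi_{n_0-1}\|_1\asymp1$.

For every neighborhood of $GZ_*$, both orbits thus lie in that neighborhood at
all times $n<n_0$, except for a number of times that is bounded uniformly in
$\gamma$. Group the steps into blocks of a fixed length $j$. By \eqref{eq-norm},
the growth of the norm over each block inside a small neighborhood lies between
$\frac c2\|\Aa_*^j\|$ and $2\|\Aa_*^j\|$. Letting first $\gamma\to\gamma_c$ and
then $j\to\infty$ gives
\begin{equation}\label{eq-exit}
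\ell^{\,n_0}\;=\;|\gamma-\gamma_c|^{-\nu+o(1)}\;.
\end{equation}

If $\gamma>\gamma_c$, Theorem~\ref{theo-phases}(i) at time $n_0-1$ bounds
$\sigma$ from above, and Lemmas~\ref{lem-window} and \ref{lem-metal} bound it
from below. They give $\sigma\asymp(\ell/b)^{n_0}=\ell^{-(d-2)n_0}$.

If $\gamma<\gamma_c$, Lemmas~\ref{lem-window} and \ref{lem-ins} give
$\xi\leq C\ell^{n_0}$. For the converse, Theorem~\ref{theo-series} allows us to
delete from $X_{n_0-1+j}$ everything but one chain of $\ell^j$ copies of
$X_{n_0-1}\in\Ww$. Each step of the associated random walk has $u\leq2$ with
probability at least $c$, by the lower bound on $\phi$ in the proof of
Lemma~\ref{lem-clt}. If all steps do, the endpoint has $u\leq4^{\ell^j}$. As
$g=2\int G\phi$, it follows that $g_{n_0-1+j}\geq(c/4)^{\ell^j}$, and therefore
$\xi\geq c\,\ell^{n_0}$. Together with \eqref{eq-exit}, this completes the proof.
\Endproof

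\begin{thebibliography}{AALR}

\bibitem[AALR]{AALR} E. Abrahams, P. W. Anderson, D. C. Licciardello, T. V.
Ramakrishnan, {\sl Scaling theory of localization: absence of quantum diffusion
in two dimensions}, Phys. Rev. Lett. {\bf 42}, 673 (1979).

\bibitem[AL]{AL} A. Aggarwal, P. Lopatto, {\sl Mobility edge for the Anderson
model on the Bethe lattice}, preprint (2025).

\bibitem[AW]{AW} M. Aizenman, S. Warzel, {\sl Resonant delocalization for random
Schr\"odinger operators on tree graphs}, J. Eur. Math. Soc. {\bf 15}, 1167
(2013).

\bibitem[Bee]{Bee} C. W. J. Beenakker, {\sl Random-matrix theory of quantum
transport}, Rev. Mod. Phys. {\bf 69}, 731 (1997).

\bibitem[BK]{BK} F. A. Berezin, F. I. Karpelevich, {\sl Zonal spherical
functions and Laplace operators on some symmetric spaces}, Dokl. Akad. Nauk SSSR
{\bf 118}, 9 (1958).

\bibitem[BO]{BO} A. N. Berker, S. Ostlund, {\sl Renormalisation-group
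calculations of finite systems}, J. Phys. C {\bf 12}, 4961 (1979).

\bibitem[BF]{BF} P. W. Brouwer, K. Frahm, {\sl Quantum transport in disordered
wires: equivalence of the one-dimensional $\sigma$ model and the
Dorokhov-Mello-Pereyra-Kumar equation}, Phys. Rev. B {\bf 53}, 1490 (1996).

\bibitem[DSZ]{DSZ} M. Disertori, T. Spencer, M. R. Zirnbauer, {\sl
Quasi-diffusion in a 3D supersymmetric hyperbolic sigma model}, Commun. Math.
Phys. {\bf 300}, 435 (2010).

\bibitem[Hoo]{Hoo} B. Hoogenboom, {\sl Spherical functions and invariant
differential operators on complex Grassmann manifolds}, Ark. Mat. {\bf 20}, 69
(1982).

\bibitem[Leb]{Leb} N. N. Lebedev, {\sl Special functions and their
applications} (Dover, New York, 1972).

\bibitem[Mar]{Mar} A. Martin, {\sl Unitarity and high-energy behavior of
scattering amplitudes}, Phys. Rev. {\bf 129}, 1432 (1963).

\bibitem[MMZ]{MMZ} A. D. Mirlin, A. M\"uller-Groeling, M. R. Zirnbauer, {\sl
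Conductance fluctuations of disordered wires: Fourier analysis on supersymmetric
spaces}, Ann. Phys. {\bf 236}, 325 (1994).

\bibitem[Mot]{Mot} N. F. Mott, {\sl Conduction in non-crystalline systems IX.
The minimum metallic conductivity}, Phil. Mag. {\bf 26}, 1015 (1972).

\bibitem[OA1]{OA1} OpenAI, {\sl Absolutely continuous spectrum for weak-disorder
Anderson models in dimensions at least three}, preprint, github.com/openai/math
(2026).

\bibitem[OA2]{OA2} OpenAI, {\sl Pure-point spectrum for the two-dimensional
Anderson model at every positive disorder}, preprint, github.com/openai/math
(2026).

\bibitem[Pou]{Pou} R. Poudevigne, {\sl Monotonicity and phase transition for the
VRJP and the ERRW}, J. Eur. Math. Soc. {\bf 26}, 789 (2024).

\bibitem[Rej]{Rej} B. Rejaei, {\sl Equivalence of the transmission-eigenvalue
density in supersymmetric and scaling theories of disordered wires without
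time-reversal symmetry}, Phys. Rev. B {\bf 53}, R13235 (1996).

\bibitem[SB]{SB} H. Schulz-Baldes, {\sl Rotation numbers for Jacobi matrices
with matrix entries}, Math. Phys. Electron. J. {\bf 13} (2007).

\bibitem[Sha]{Sha} B. Shapiro, {\sl Renormalization-group transformation for the
Anderson transition}, Phys. Rev. Lett. {\bf 48}, 823 (1982).

\bibitem[Weg]{Weg} F. Wegner, {\sl Electrons in disordered systems. Scaling near
the mobility edge}, Z. Phys. B {\bf 25}, 327 (1976).

\bibitem[YY]{YY} F. Yang, J. Yin, {\sl Delocalization and bulk universality for
finite-volume Anderson models at weak disorder}, arXiv:2612.36895.

\bibitem[Zir]{Zir} M. R. Zirnbauer, {\sl Super Fourier analysis and localization
in disordered wires}, Phys. Rev. Lett. {\bf 69}, 1584 (1992).

\end{thebibliography}

\end{document}
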